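\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\BG}{B\overline{\Gamma}}
\newcommand{\vs}{\vspace{0.25cm}}

\begin{document}

\title{On the connectivity of Haefliger's classifying space\\ in H\"older regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the classifying space for framed $C^{1+\alpha}$ foliations of codimension $n$ is $(n+m)$-connected whenever $\alpha<n/m$. For $n=1$, new cocycles show that this gives the exact connectivity if $\alpha<1/3$ and $1/\alpha$ is not an integer. For $n\geq 2$, it gives the connectivity up to an additive constant depending only on $n$.
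\end{abstract}

\section*{Introduction}

The following question lies behind this article:

\vs

\textit{How differentiable must a foliation be in order to have homotopy invariants other than its normal bundle?}

\vs

Such invariants are governed by Haefliger's space $\BG_n^r$, which classifies $C^r$ Haefliger structures of codimension $n$ with trivialized normal bundle \cite{haefliger}. By a theorem of J.~Mather and W.~Thurston, its $n$-fold loop space has the homology of $\overline{B}\Diff_c^r(\R^n)$, the classifying space for compactly supported foliated products. For $n=1$, this is the homology of the discrete group $\Diff_c^r(\R)$.

The answer changes drastically between $C^1$ and $C^2$. For $r\geq 2$, the real Pontryagin ring of the normal bundle vanishes above degree $2n$ \cite{bott}, and the Godbillon-Vey class prevents $\BG_n^r$ from being $(2n+1)$-connected. For $r=1$, a celebrated theorem of T.~Tsuboi \cite{tsuboi89} says that $\BG_n^1$ is weakly contractible. We study the transition between these two regimes. Throughout, $0<\alpha<1$, and a map is $C^{1+\alpha}$ if its derivative is $\alpha$-H\"older continuous.

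\vs

\noindent{\bf Problem.} {\em Find the connectivity $\kappa(n,\alpha)$ of $\BG_n^{1+\alpha}$. Does it tend to infinity as $\alpha\to0$? Is it infinite for small $\alpha$?}

\vs

Mather's work on commutators \cite{mather-comm} gives $\kappa\geq n+1$. Tsuboi \cite{tsuboi85,tsuboi89} proved that $\BG_n^r$ is $(n+m)$-connected for $r$ below roughly $n/m$. For $r>1$, this stays within the range $2n$ of the Haefliger-Thurston conjecture, as does the $(2n-1)$-connectivity announced in \cite{meigniez}, which we do not use; see \cite{hurder,nariman} for accounts of the subject. In the other direction, S.~Hurder and A.~Katok \cite{HK} extended the Godbillon-Vey class to $\alpha>1/2$, so that $\kappa(1,\alpha)=2$ in that range by \cite{thurston72}. Tsuboi showed that this extension breaks down below $1/2$ \cite{tsuboi90,tsuboi95}. To our knowledge, the inequality $\kappa(n,\alpha)>2n$ was not known for any $n$ and any $\alpha>0$, and no upper bound was known for small $\alpha$.

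\vs

\noindent{\bf Theorem A.} {\em If $\alpha<n/m$, then $H_j(\overline{B}\Diff_c^{1+\alpha}(\R^n))=0$ for $1\leq j\leq m$. In particular, $H_m(\Diff_c^{1+\alpha}(\R))=0$ for $\alpha<1/m$.}

\vs

Thus $1/2$ is the critical exponent for the second homology of $\Diff_c^{1+\alpha}(\R)$, and the union of these groups over all $\alpha>0$ is acyclic. One might guess that each of them is acyclic once the Godbillon-Vey class has disappeared. However, other classes take its place.

\vs

\noindent{\bf Theorem B.} {\em If $m\geq4$ and $\frac1m<\alpha<\frac1{m-1}$, then $H_m(\Diff_c^{1+\alpha}(\R))$ surjects onto $\R$.}

\vs

In higher codimension, the obstruction is a form of Bott's theorem that holds for every positive exponent.

\vs

\noindent{\bf Theorem C.} {\em For a $C^{1+\alpha}$ Haefliger structure of codimension $n$ on a CW complex, the real Pontryagin ring of the normal bundle vanishes in all degrees}
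$$k>\min\Big\{\frac{2n}{\alpha}\,,\ \frac n\alpha+\frac{n(n+3)}2\Big\}.$$

The first bound is in the spirit of \cite{HK}. The second is the one that matches Theorem A for small $\alpha$. Together with the Mather-Thurston theorem, these results give the

\vs

\noindent{\bf Corollary.} {\em
\begin{enumerate}
\item If $\alpha<1/3$ and $1/\alpha\notin\Z$, then $\kappa(1,\alpha)=\lceil1/\alpha\rceil$.
\item If $n\geq2$, then for every $\alpha$,
$$\frac n\alpha+n-1\ \leq\ \kappa(n,\alpha)\ \leq\ \frac n\alpha+\frac{n(n+3)}2+2.$$
\item If $n\geq3$ is odd, then Bott's vanishing above degree $2n$ holds in class $C^{1+\alpha}$ for $\alpha>\frac n{n+1}$, and fails for $\alpha<\frac n{n+1}$.
\end{enumerate}}

Our argument resembles the way E.~Jorquera, A.~Navas and C.~Rivas \cite{JNR} find the sharp exponent for the nilpotent group $N_4$, building on \cite{pixton,tsuboi95,DKN}. Placing a piece of an action with distortion $a$ on an interval of length $\ell$ costs $a/\ell^\alpha$ in H\"older norm. The lengths must be summable, so the exponent is decided by counting pieces. A similar count applies to cycles. An $m$-cycle splits into about $N^m$ simplices of distortion $1/N$, and these fit into disjoint cubes of side about $N^{-m/n}$, at the cost $N^{m\alpha/n-1}$. The same count, read backwards, produces the cycles of Theorem~B.

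Subdividing and displacing chains is a method of Tsuboi \cite{tsuboi85,tsuboi89}, which extends Mather's infinite repetition \cite{mather71}. In degree one, the use of a fixed point theorem is due to Mather \cite{mather-comm}. What we add is an induction on Lipschitz families of cycles, which lets Banach's fixed point theorem work in every degree.

Some cases escape our results: the exponents $\alpha=n/m$ in Theorem~A, an upper bound for $\kappa(1,\alpha)$ when $1/3<\alpha<1/2$ or $1/\alpha\in\Z$, and the exact additive constant for $n\geq2$.

\vs

In \S\ref{sec-products}, we set up the chain complexes, derive the Corollary, and state a version of Theorem~A with parameters. Theorems B and C are proved in \S\ref{sec-bounding}. The version with parameters is proved in \S\ref{sec-vanishing}, which does not depend on \S\ref{sec-bounding}.

Homology has integer coefficients, and the homology of a group is that of the underlying discrete group.

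\section{Foliated products}
\label{sec-products}

Let $G:=\Diff_c^{1+\alpha}(\R^n)$. For $g\in G$, we set
$$|g|:=\max\{\|g-id\|_\infty,\ \|Dg-I\|_\infty,\ [Dg]_\alpha\},$$
where $[\,\cdot\,]_\alpha$ is the H\"older seminorm. A {\em $p$-simplex} is a family $\sigma=(\sigma_t)_{t\in\Delta^p}$ of elements of $G$ supported in a common compact set, where $(\sigma_t)$ is identified with $(\sigma_tg)$ for each $g\in G$. We normalize it by $\sigma_{v_0}=id$, where $v_0$ is the first vertex. Its {\em support} is the closure of the set of points moved by some $\sigma_t\sigma_s^{-1}$. The simplices for which $(t,x)\mapsto\sigma_t(x)$ is $C^{1+\alpha}$ form the simplicial set $\overline BG$. The following classical result is needed only for the Corollary.

\begin{thm}[\cite{haefliger,mather-hom,thurston74}]\label{thm-MT}
The space $\BG_n^{1+\alpha}$ is $n$-connected, and there is a homology equivalence $\overline BG\to\Omega^n\BG_n^{1+\alpha}$.
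\end{thm}

\noindent{\em Proof of the Corollary:} By Theorem \ref{thm-MT} and the Hurewicz theorem, $\kappa\geq n+m$ if and only if $H_j(\overline BG)=0$ for $1\leq j\leq m$. Theorem A thus gives $\kappa\geq n+\lceil n/\alpha\rceil-1$, and Theorem B gives equality in item 1.

Next, $\BG_n^{1+\alpha}$ is the homotopy fiber of the map $B\Gamma_n^{1+\alpha}\to BO(n)$ classifying the normal bundle. This map is therefore injective on cohomology in degrees at most $\kappa+1$. For $n\geq2$, no power of $p_1$ vanishes in $H^*(BO(n);\R)$. Applying Theorem C to the least multiple of $4$ exceeding $n/\alpha+n(n+3)/2$, we get item 2.

In item 3, if $\alpha>n/(n+1)$, then every even $k>2n$ exceeds $2n/\alpha$. If $\alpha<n/(n+1)$, then $\kappa\geq2n+1$, so $p_1^{(n+1)/2}$ is nonzero on $B\Gamma_n^{1+\alpha}$. $\hfill\square$

\vs

For our estimates, another class of simplices is more convenient. Define
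$$\|\sigma\|:=\sup_{s\neq t}\frac{|\sigma_t\sigma_s^{-1}|}{|t-s|},\qquad
\dist(\sigma,\sigma'):=\sup_{t,x}|\sigma_t(x)-\sigma'_t(x)|,$$
the latter with normalized representatives. Let $X$ be the simplicial set of all simplices of finite norm. Equivalently, $t\mapsto\sigma_t-id$ is required to be a Lipschitz map into the Banach space $C^{1+\alpha}$.

A set of simplices is {\em bounded} if the norms are bounded and the supports lie in a common compact set. The maps $\sigma_t\sigma_s^{-1}$ are then uniformly bi-Lipschitz. For a metric space $P$, we let $X(P)$ be the simplicial set whose $p$-simplices are the maps $P\to X_p$ that have bounded image and are Lipschitz for $\dist$. Note that boundedness refers to the $C^{1+\alpha}$ norm, whereas the Lipschitz condition refers only to the uniform distance. The simplicial set $X(P)$ has a single vertex, and each Lipschitz map $u:P'\to P$ induces $u^*:X(P)\to X(P')$.

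We use three operations on simplices. All of them make sense in $X(P)$.

\begin{enumerate}
\item[(a)] ({\em Restriction}) If $\phi:\Delta^q\to\Delta^p$ is affine, then
$$\|\sigma\circ\phi\|\leq\mathrm{Lip}(\phi)\|\sigma\|,\qquad
\dist(\sigma\circ\phi,\sigma'\circ\phi)\leq(1+L^2)\,\dist(\sigma,\sigma').$$
Here $L$ is a bi-Lipschitz constant for all $\sigma_t$ and $\sigma'_t$; it enters when we renormalize.

\item[(b)] ({\em Scaling}) For a homothety $a(x)=\rho x+v$ with $\rho>0$, let $\sigma^a:=(a\sigma_ta^{-1})$. This multiplies distances by $\rho$. If $\rho\leq1$, then $\|\sigma^a\|\leq\rho^{-\alpha}\|\sigma\|$.

\item[(c)] ({\em Juxtaposition}) If $\sigma^1,\ldots,\sigma^M$ are normalized $p$-simplices supported in given disjoint cubes, let $\bigoplus_j\sigma^j:=(\sigma^1_t\cdots\sigma^M_t)$. This commutes with restriction, and
$$\Big\|\bigoplus_j\sigma^j\Big\|\leq2\max_j\|\sigma^j\|,\qquad
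\dist\Big(\bigoplus_j\sigma^j,\bigoplus_j\tau^j\Big)\leq\max_j\dist(\sigma^j,\tau^j).$$
\end{enumerate}

We also need the edgewise subdivision \cite{freudenthal}. Identify $\Delta^p$ with the set $\{1\geq y_1\geq\cdots\geq y_p\geq0\}$, and cut it along the hyperplanes on which $Ny_i$ or $N(y_i-y_j)$ is an integer. This gives $N^p$ simplices. The vertices of each are totally ordered by the coordinatewise order, which yields an affine parametrization $\phi$ with $\mathrm{Lip}(\phi)\leq C_p/N$. The construction is compatible with faces. Hence
$$\mathrm{Sd}_N\,\sigma:=\sum_\phi\pm\,\sigma\circ\phi,$$
with signs given by the orientations, is a chain map. The usual cone construction provides a chain homotopy to the identity that consists of restrictions.

\begin{lem}\label{lem-basic}
Subdivision and scaling induce the identity on $H_*(X(P))$. Moreover, $H_*(X)\cong H_*(\overline BG)$, and for $n=1$ these groups equal $H_*(G)$.
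\end{lem}

\noindent{\em Proof:} Subdivision was treated above. Given a homothety $a$ and a cycle, choose a smooth compactly supported isotopy $(a_s)$ with $a_0=id$ and $a_1=a$ on the supports of its simplices. The prisms $(s,t)\mapsto a_s\sigma_t$ are compatible with faces and with right multiplication. Triangulating them gives a homology in $X(P)$ between the cycle and its scaled copy.

Call a simplex {\em affine} if $\sigma_t$ depends affinely on $t$. Affine simplices form a subcomplex of both $X$ and $\overline BG$, stable under restriction. After a fine subdivision of a chain in either complex, all maps $\sigma_t\sigma_s^{-1}$ are $C^1$ close to the identity. Each simplex can then be replaced by the affine one with the same vertices. This replacement commutes with faces, fixes affine simplices, and is joined to the identity by the straight-line homotopy. Hence both inclusions are homology isomorphisms.

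For $n=1$, the set $G$ is convex. Affine simplices then correspond to all tuples $(g_0,\ldots,g_p)$ modulo right multiplication, and these form the standard complex of $G$. $\hfill\square$

\vs

Theorem A is therefore the case of a one-point space $P$ in the next statement, whose proof is given in \S\ref{sec-vanishing}.

\begin{prop}\label{prop-main}
If $m\alpha<n$, then $H_j(X(P))=0$ for $1\leq j\leq m$ and every metric space $P$.
\end{prop}

\section{Bounding the connectivity}
\label{sec-bounding}

\subsection{A cocycle on the line}
\label{sec-cocycle}

Here and in \S\ref{sec-B}, we let $n=1$, $m\geq4$ and $\frac1m<\alpha<\frac1{m-1}$. The group $G$ acts diagonally on the space of configurations $x=(x_0<\cdots<x_m)$. On this space, set
$$\ell:=x_m-x_0,\qquad t_i:=\frac{x_i-x_0}\ell,\qquad
\lambda:=\frac{dx_0\cdots dx_m}{\ell^{m+1}}=\frac{dx_0\,d\ell}{\ell^2}\,dt_1\cdots dt_{m-1}.$$
The functions $t_i$ and the measure $\lambda$ are invariant under homotheties.

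Choose $0=\tau_0<\cdots<\tau_m=1$ so that the ratios $(\tau_b-\tau_a)/(\tau_c-\tau_a)$, for $a<b<c$, are pairwise distinct. A generic choice will do. For $1\leq i\leq m-1$, take small disjoint closed intervals $I_i\subset(0,1)$ centered at the $\tau_i$. Let $\chi\geq0$ be a smooth function supported in $\prod_iI_i$ and positive at $(\tau_1,\ldots,\tau_{m-1})$, and put
$$\mu:=\chi(t_1,\ldots,t_{m-1})\,\lambda.$$
If the $I_i$ are small enough, the following holds.

\begin{enumerate}
\item[$(*)$] If $x$ is in the support of $\mu$ and every $I_i$ contains a coordinate of $x$, then $x_i$ is the only coordinate in $I_i$, for each $i$.
\end{enumerate}

Indeed, suppose $x_a,x_b,x_c$ lie in $I_i,I_{i+1},I_{i+2}$. Then $(x_b-x_a)/(x_c-x_a)$ is close both to the ratio of $(\tau_a,\tau_b,\tau_c)$ and to that of $(\tau_i,\tau_{i+1},\tau_{i+2})$, which forces $(a,b,c)=(i,i+1,i+2)$. This argument needs three intervals, whence the hypothesis $m\geq4$.

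We now define
\begin{align*}
\Psi(g_0,\ldots,g_{m-1})&:=\int\prod_{i=1}^{m-1}(t_i\circ g_i-t_i\circ g_{i-1})\ g_{m-1}^*\mu,\\
\Phi(g_0,\ldots,g_m)&:=\int\prod_{i=1}^{m-1}(t_i\circ g_i-t_i\circ g_{i-1})\ (g_m^*\mu-g_{m-1}^*\mu).
\end{align*}
The last factor is modelled on the Liouville cocycle used in \cite{navas}.

\begin{lem}\label{lem-cocycle}
The integral $\Phi$ converges absolutely and defines an $m$-cocycle of $G$. When evaluated on the vertices of the simplices in a bounded set, it is bounded and $\dist$-continuous. On the subgroup $G':=\Diff_c^{3/2}(\R)$, the integral $\Psi$ converges absolutely as well, and $\delta\Psi=(-1)^{m-1}\Phi$.
\end{lem}

\noindent{\em Proof:} Let $g$ be supported in $[-R,R]$. By the Mean Value Theorem, the numbers $Dg(x_i)$ and the difference quotients of $g$ between coordinates of $x$ agree up to factors $1+O(\ell^\alpha)$. The density of $g^*\mu$ with respect to $\lambda$ is
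$$\chi(t(gx))\prod_{i=0}^m\frac{Dg(x_i)\,\ell(x)}{\ell(gx)}.$$
Therefore
$$|t_i\circ g-t_i|\leq C\min\{\ell^\alpha,\ell^{-1}\},\qquad
|g^*\mu-\mu|\leq C\min\{\ell^\alpha,1\}\,\lambda,$$
where $C$ depends only on bounds for $R$, $|g|$ and $|g^{-1}|$. Both differences vanish unless $x_0\in[-R-\ell,R]$. So the integral defining $\Phi$ is dominated by a multiple of
$$\int_0^1\ell^{m\alpha-2}\,d\ell+\int_1^\infty\ell^{-m}\,d\ell<\infty.$$
On bounded sets, uniform convergence implies $C^1$ convergence, so continuity follows by dominated convergence. For $\Psi$ on $G'$, the exponent $m\alpha$ is replaced by $(m-1)/2$, which also exceeds $1$.

Both integrals are invariant under right multiplication, by a change of variables. Finally, view $g\mapsto t_i\circ g$ and $g\mapsto g^*\mu$ as $0$-cochains. The two integrands are the cup products
$$\delta t_1\cup\cdots\cup\delta t_{m-1}\cup\mu\qquad\mbox{and}\qquad\delta t_1\cup\cdots\cup\delta t_{m-1}\cup\delta\mu.$$
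Hence the identities $\delta\Phi=0$ and $\delta\Psi=(-1)^{m-1}\Phi$ hold before integration. $\hfill\square$

\subsection{Proof of Theorem B}
\label{sec-B}

We construct $(m-1)$-cycles of bounded norm on which $\Psi$ is large, and then fill them in two ways.

Let $\xi_i\geq0$ be a smooth function supported in the interior of $I_i$, with $\xi_i(\tau_i)>0$ and $|\xi_i|,|D\xi_i|\leq1/2$. Given integers $L\geq3$ and $M\geq1$, and a real number $0\leq a\leq M^{-\alpha}$, define $f_1,\ldots,f_{m-1}$ by
$$f_i^{-1}(y):=y-a\sum_{k=0}^{M-1}\xi_i(y-kL).$$
These maps have disjoint supports. Thus they commute and define the torus cycle
$$T:=\sum_{\pi}\mathrm{sgn}(\pi)\,\big(id,\ f_{\pi(1)},\ f_{\pi(2)}f_{\pi(1)},\ \ldots,\ F\big),\qquad F:=f_1\cdots f_{m-1},$$
where $\pi$ runs over the permutations of $\{1,\ldots,m-1\}$.

\begin{lem}\label{lem-torus}
There exist $L$ and $c>0$ such that $\Psi(T)\geq cMa^{m-1}$ for all $M$ and $a$.
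\end{lem}

\noindent{\em Proof:} In the variable $y=Fx$, all terms are integrated against $\mu$. The $i$-th factor in the term of $\pi$ is the variation of $t_i$ produced by $f_{\pi(i)}$. Hence the integrand vanishes unless the support of every $f_i$ contains a coordinate of $y$.

If $\ell(y)<L-1$, then $y$ meets at most one of the blocks $[kL,kL+1]$. By $(*)$, at a configuration that contributes, $f_i$ moves only the $i$-th coordinate, so it changes only $t_i$. Thus only the identity permutation survives, and the integrand is $\prod_i\big(a\,\xi_i(y_i-kL)/\ell\big)$. These configurations contribute at least $c_0Ma^{m-1}$, where
$$c_0:=\int_{\ell<2}\ell^{1-m}\prod_{i=1}^{m-1}\xi_i(y_i)\ d\mu(y)>0.$$

If $\ell(y)\geq L-1$, then each factor is $O(a/\ell)$. For a given $\ell$, the relevant values of $y_0$ form a set of length at most $M(\ell+1)$. The absolute value of this contribution is thus at most $CMa^{m-1}\int_{L-1}^\infty\ell^{-m}d\ell$, with $C$ independent of $L$, $M$ and $a$. It suffices to take $L$ large. $\hfill\square$

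\vs

Fix such an $L$, and conjugate everything by $x\mapsto x/(ML)$. This does not change $\Psi(T)$. The $f_i$ are now supported in $[0,1]$, and $|f_i^{\pm1}|\leq Ca(ML)^\alpha\leq CL^\alpha$.

Let $P$ be the set of all tuples $(f_1,\ldots,f_{m-1})$ obtained as $M$ and $a$ vary, with the uniform distance. Realized by affine simplices, the cycles $T$ form a single cycle of $X(P)$. Since $(m-1)\alpha<1$, it bounds by Proposition \ref{prop-main}. Passing to vertices, we get chains $w$ of the group $G$ with $\partial w=T$. By Lemma \ref{lem-cocycle}, the function $\Phi(w)$ is bounded and continuous on $P$.

For the second filling, let $H$ be the subgroup of $G'$ of elements supported in the interiors of the $M$ copies of $I_1$. It is a product of $M$ groups isomorphic to $G'$, so it is perfect by Theorem A in degree one. It contains $f_1$ and commutes with $f_2,\ldots,f_{m-1}$. The class of $T$ is the image of the cross product of $[f_1]\in H_1(H)=0$ with the torus of $f_2,\ldots,f_{m-1}$. Hence $T=\partial w'$ for some chain $w'$ of $G'$.

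Now $w'-w$ is an $m$-cycle of $G$, and Lemma \ref{lem-cocycle} gives
$$\Phi(w'-w)=(-1)^{m-1}\Psi(T)-\Phi(w).$$
For fixed $M$, the right side is continuous in $a$. At $a=0$, it is bounded independently of $M$. At $a=M^{-\alpha}$, its absolute value is at least $cM^{1-(m-1)\alpha}-O(1)$, which tends to infinity with $M$. So the image of the homomorphism $\Phi:H_m(G)\to\R$ contains an interval, and hence equals $\R$. $\hfill\square$

\subsection{Proof of Theorem C}

Put $q:=n(n+3)/2$. It suffices to evaluate on cycles, so we may assume that the Haefliger structure lives on a finite complex, or on an open subset of Euclidean space with the same homotopy type. It is then induced from its graph \cite{haefliger}, which is a manifold $W$ with a $C^{1+\alpha}$ foliation of codimension $n$. Fix a $C^1$ singular cycle $z$ in $W$, of even dimension $k$. We work in a small neighborhood of $z$.

Choose a finite cover by small open sets $U_i$, with distinguished submersions $f_i:U_i\to\R^n$ such that $f_i=\gamma_{ij}\circ f_j$ on $U_i\cap U_j$. We may assume that the $C^{1+\alpha}$ diffeomorphisms $\gamma_{ij}$ are defined, and satisfy $\gamma_{ij}\gamma_{jl}=\gamma_{il}$, on neighborhoods of the closures of the relevant sets. The normal bundle is given by the cocycle $g_{ij}:=D\gamma_{ij}\circ f_j$. Fix $C^1$ functions $\psi_i$, compactly supported in $U_i$, with $\sum_i\psi_i^2=1$ near $z$.

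Fix continuous metrics on $TW$ and on the normal bundle. For small $\varepsilon>0$, we stretch the transverse directions by setting
$$|v|_\varepsilon^2:=|v|^2+\varepsilon^{-2}|v^\perp|^2,$$
where $v^\perp$ is the image of $v$ in the normal bundle. Only $n$ directions are stretched, so $z$ has volume $O(\varepsilon^{-n})$. All forms will be measured in this metric. In particular, $d\psi_i$ and $df_i/\varepsilon$ are bounded. We write $u=O_1(\delta)$ at a point if both $u$ and $du$ are $O(\delta)$ there. Implied constants depend neither on the point nor on $\varepsilon$.

The next lemma is the main step. It is a variant of the quadratic commutator estimate of \cite{CET}.

\begin{lem}\label{lem-smooth}
There are $C^1$ matrix functions $\Lambda_{ij}=g_{ij}+O(\varepsilon^\alpha)$ on $U_i\cap U_j$, with $\Lambda_{ii}=I$, such that:
\begin{enumerate}
\item $\Lambda_{ij}\Lambda_{jl}-\Lambda_{il}=O_1(\varepsilon^{2\alpha})$.
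\item At each point there are bounded covectors $\theta_1,\ldots,\theta_q$ such that every entry of every $d\Lambda_{ij}$ is, up to an error $O(\varepsilon^{2\alpha})$, a linear combination of the $\theta_s$ with coefficients $O(\varepsilon^\alpha)$.
\end{enumerate}
\end{lem}

\noindent{\em Proof:} Let $\varphi$ be a smooth radial function on $\R^n$ with compact support and integral $1$. For $x\in\R^n$ and a positive definite symmetric matrix $A$, put
$$K_{x,A}(y):=\frac{\varphi\big(A^{-1/2}(y-x)/\varepsilon\big)}{\varepsilon^n\sqrt{\det A}},\qquad
Su(x,A):=\int u(y)K_{x,A}(y)\,dy.$$
If $L$ is an invertible affine map with linear part $b$, then
\begin{equation}\label{eq-equiv}
S(u\circ L)(x,A)=Su(Lx,\,bAb^T).
\end{equation}
The matrices $A$ will stay in a compact set. Thus, if $|u|\leq\delta$ on the support of $K_{x,A}$, then $Su$ and its first two derivatives in the variables $(x/\varepsilon,A)$ are $O(\delta)$ at $(x,A)$.

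We smooth twice, using the first smoothing to choose the shape of the kernel for the second:
$$g'_{ij}:=S(D\gamma_{ij})(f_j,I),\qquad A_i:=\sum_l\psi_l^2\,g'_{il}(g'_{il})^T,\qquad
\Lambda_{ij}:=S(D\gamma_{ij})(f_j,A_j).$$
Fix a point $w$. At $w$, we have $g'_{ij}=g_{ij}(w)+O_1(\varepsilon^\alpha)$, where $g_{ij}(w)$ is regarded as a constant. Hence the $A_i$ stay in a compact set of positive matrices, the $dA_i$ are bounded, and at $w$,
\begin{equation}\label{eq-metric}
df_j=g_{jl}(w)\,df_l,\qquad A_j=g_{jl}(w)\,A_l\,g_{jl}(w)^T+O_1(\varepsilon^\alpha).
\end{equation}
Each entry of $d\Lambda_{ij}$ is a combination, with coefficients $O(\varepsilon^\alpha)$, of the $q=n+n(n+1)/2$ components of $(df_j/\varepsilon,dA_j)$. By (\ref{eq-metric}), these are bounded combinations of the components of $(df_l/\varepsilon,dA_l)$ for one fixed $l$, up to $O(\varepsilon^\alpha)$. This proves item 2.

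For item 1, write $\eta:=\gamma_{jl}$, and let $L$ be the affine map tangent to $\eta$ at $f_l(w)$. Write also
$$D\gamma_{ij}=a+u,\qquad D\eta=b+v,\qquad\mbox{where }\ a:=g_{ij}(w),\ \ b:=g_{jl}(w).$$
The functions $u$ and $v$ are $O(\varepsilon^\alpha)$ on balls of radius $O(\varepsilon)$ around $f_j(w)$ and $f_l(w)$, respectively. Since $D\gamma_{il}=(a+u\circ\eta)(b+v)$, expanding gives, at $w$,
$$\Lambda_{ij}\Lambda_{jl}-\Lambda_{il}=\big[Su(f_j,A_j)-S(u\circ\eta)(f_l,A_l)\big]\,b+O_1(\varepsilon^{2\alpha}).$$
By (\ref{eq-metric}), (\ref{eq-equiv}) and the bound on two derivatives of $Su$,
$$Su(f_j,A_j)=S(u\circ L)(f_l,A_l)+O_1(\varepsilon^{2\alpha}).$$
Finally, $S(u\circ L)-S(u\circ\eta)$ is the integral of $u$ against the measure $L_*(K\,dy)-\eta_*(K\,dy)$, where $K=K_{x,A}$. Its derivatives in $(x/\varepsilon,A)$ are obtained by replacing $K$ with the corresponding derivatives. After rescaling source and target by $1/\varepsilon$, these kernels are bounded in $C^1$, and $\eta$ is $O(\varepsilon^\alpha)$ close to $L$ in $C^1$ near their supports. Each of these measures therefore has total variation $O(\varepsilon^\alpha)$. As $u=O(\varepsilon^\alpha)$, item 1 follows. $\hfill\square$

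\vs

We now turn this approximate cocycle into a connection. The block matrix $R:=(\psi_i\psi_j\Lambda_{ij})$ satisfies $R^2-R=O_1(\varepsilon^{2\alpha})$. Hence
$$\Pi:=\tfrac12+\big(R-\tfrac12\big)\big(1+4(R^2-R)\big)^{-1/2}$$
is a $C^1$ field of idempotents with $\Pi=R+O_1(\varepsilon^{2\alpha})$. It is uniformly close to the idempotent $(\psi_i\psi_jg_{ij})$, so its image is isomorphic to the normal bundle. A given class of degree $k$ in the Pontryagin ring is thus represented by a fixed invariant polynomial of degree $k/2$ in the curvature $\Pi\,d\Pi\wedge d\Pi$. The $C^1$ regularity suffices here, because this form is the pullback by $\Pi$ of a smooth closed form on the manifold of idempotents of rank $n$.

On $U_l$, consider the block column $u:=(\psi_i\Lambda_{il})_i$ and the block row $v:=(\psi_i\Lambda_{li})_i$. Up to $O_1(\varepsilon^{2\alpha})$, we have $vu=I$ and $uv=\Pi$. Therefore $\tilde u:=\Pi u$ and $\tilde v:=(v\Pi u)^{-1}v\Pi$ differ from $u$ and $v$ by $O_1(\varepsilon^{2\alpha})$, and they satisfy $\tilde v\tilde u=I$ and $\tilde u\tilde v=\Pi$ exactly. In the frame $\tilde u$, the curvature is
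$$\Omega=d\tilde v\wedge d\tilde u+\tilde v\,d\tilde u\wedge\tilde v\,d\tilde u
=dv\wedge du+v\,du\wedge v\,du+O(\varepsilon^{2\alpha}).$$
Since $d\psi_i\wedge d\psi_i=0$, every nonzero term of $dv\wedge du$ contains some $d\Lambda_{il}$ or $d\Lambda_{li}$. Since $\sum_i\psi_i\,d\psi_i=0$, the same holds for $v\,du$ up to $O(\varepsilon^{2\alpha})$. By Lemma \ref{lem-smooth}, each entry of $\Omega$ is thus of the form
$$\sum_{s=1}^q\theta_s\wedge O(\varepsilon^\alpha)+O(\varepsilon^{2\alpha}).$$

Expand a product of $k/2$ such entries. A nonzero term contains each $\theta_s$ at most once, so it has at most $\min\{k/2,q\}$ factors of the first kind. The value of our class on $z$ is therefore
$$O\big(\varepsilon^{\alpha\max\{k/2,\;k-q\}-n}\big).$$
Under the hypothesis of Theorem C, the exponent is positive. Since the value does not depend on $\varepsilon$, it is zero. $\hfill\square$

\section{The vanishing}
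\label{sec-vanishing}

It remains to prove Proposition \ref{prop-main}. We argue by induction. Assume that $m\alpha<n$ and that $H_j(X(P))=0$ for $0<j<m$ and all $P$. For $m=1$, the latter assumption is empty.

\subsection{Closing up simplices}

Let $Q:=[0,1]^n$, and let $B_p$ be the set of $p$-simplices supported in $Q$ with norm at most $1$, endowed with $\dist$. The bounds defining $B_p$, and the resulting bi-Lipschitz bounds, pass to uniform limits by the Arzel\`a-Ascoli theorem. Hence $B_p$ is complete. By ({\em Restriction}), the face maps are Lipschitz maps $B_p\to B_{p-1}$.

Call a $p$-simplex of $X(P)$ {\em small} if it takes values in $B_p$. Small simplices are exactly the Lipschitz maps $x:P\to B_p$, and their faces are small. The identity map of $B_p$ is a small simplex $\iota_p$ of $X(B_p)$, and $x=x^*\iota_p$.

\begin{lem}\label{lem-close}
There is an $m$-cycle $c$ of $X(B_m)$ such that, for every $P$, each $m$-cycle $z=\sum_in_ix_i$ made of small simplices of $X(P)$ satisfies $z=\sum_in_i\,x_i^*c$.
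\end{lem}

\noindent{\em Proof:} We use acyclic models. For $0\leq p<m$, we choose $(p+1)$-chains $h_p$ of $X(B_p)$ and set $h(x):=x^*h_p$ for each small $p$-simplex $x$. We do this in such a way that $\partial h+h\partial$ is the identity on small chains of degrees $1,\ldots,m-1$.

Start with $h_0:=0$. Once $h$ is defined below degree $p$, consider
$$c_p:=\iota_p-h(\partial\iota_p).$$
This is a cycle. For $p=1$, this holds because there is only one vertex. For $p\geq2$, it holds because $\partial h(\partial\iota_p)=\partial\iota_p$. If $p<m$, the induction hypothesis provides $h_p$ with $\partial h_p=c_p$, and pulling back this equality gives the desired identity in degree $p$.

Finally, let $c:=c_m$. Then $\sum_in_i\,x_i^*c=z-h(\partial z)=z$. $\hfill\square$

\vs

For a small $m$-simplex $x$ of $X(P)$, we write $\langle x\rangle:=[x^*c]\in H_m(X(P))$. By scaling and then subdividing, every $m$-cycle of $X(P)$ is homologous to one made of small simplices. So the classes $\langle x\rangle$ generate $H_m(X(P))$, and we only need to prove that
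\begin{equation}\label{eq-goal}
[c]=0\quad\mbox{in }H_m(X(B_m)).
\end{equation}

\begin{lem}\label{lem-add}
There is a cube $Q'$ with the following property. Let $Z\subset X(B_m)$ consist of the simplices supported in $Q'$. Then $c$ is a cycle of $Z$, and for any simplicial maps $\phi_1,\ldots,\phi_M:Z\to X(P)$ whose images are supported in disjoint cubes,
$$\Big(\bigoplus_j\phi_j\Big)_*[c]=\sum_j(\phi_j)_*[c].$$
\end{lem}

\noindent{\em Proof:} Let $Y:=X(B_m)$. By the induction hypothesis and the K\"unneth formula, $H_m(Y\times Y)=H_m(Y)\oplus H_m(Y)$. Hence the diagonal image of $c$ is homologous to the sum of its images in the two factors. This homology involves finitely many simplices, and we let $Q'$ contain their supports as well as those of the simplices of $c$. The homology then takes place in $Z\times Z$.

Pushing it forward by $(\sigma,\sigma')\mapsto\phi_1(\sigma)\oplus\phi_2(\sigma')$ gives the formula for two maps. The same argument applies to the pair $\phi_1\oplus\cdots\oplus\phi_{M-1}$ and $\phi_M$, so the general case follows by induction on $M$. $\hfill\square$

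\vs

It is essential below that $c$ and $Q'$ do not depend on $M$.

\subsection{The fixed point}

Write $c$ as a sum of $K$ simplices with signs. We may assume $K\geq1$. For a large integer $N$, to be fixed shortly, write
$$\mathrm{Sd}_N\,c=\sum_{i=1}^M\epsilon_ie_i,\qquad M:=KN^m,\quad\epsilon_i=\pm1.$$
Each $e_i$ is a map from $B_m$ to the set of simplices supported in $Q'$. By ({\em Restriction}), there is a constant $C$, independent of $N$ and $i$, such that for all $y,y'\in B_m$,
$$\|e_i(y)\|\leq C/N,\qquad\dist(e_i(y),e_i(y'))\leq C\,\dist(y,y').$$

Choose homotheties $a_0,\ldots,a_M$ of a common ratio $\rho$ that send $Q'$ onto disjoint cubes in $Q$. We can take $\rho$ comparable to $N^{-m/n}$, with constants independent of $N$. For $y_0\in B_m$ and $y=(y_1,\ldots,y_M)\in B_m^M$, define
$$E_i(y_0,y):=\bigoplus_{j=0}^Me_i(y_j)^{a_j},\qquad E'_i(y):=\bigoplus_{j=1}^Me_i(y_j)^{a_j}.$$
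We give products of copies of $B_m$ the maximum distance. By ({\em Scaling}) and ({\em Juxtaposition}), these maps are $C\rho$-Lipschitz, and their values have norm at most
$$\frac{2C}{N\rho^\alpha}=O\big(N^{m\alpha/n-1}\big).$$
Here we use the hypothesis $m\alpha<n$. It allows us to fix $N$ so large that all the $E_i$ and $E'_i$ take values in $B_m$ and are $\frac12$-Lipschitz.

Now let $y_0,\ldots,y_M$ be small $m$-simplices of some $X(P)$, and consider the simplicial map
$$\phi:Z\to X(P),\qquad\phi(\sigma):=\bigoplus_{j=0}^M(y_j^*\sigma)^{a_j}.$$
We compute the class of $\phi(c)$ in two ways. By Lemmas \ref{lem-add} and \ref{lem-basic}, it equals $\sum_j\langle y_j\rangle$. On the other hand, $\phi(c)$ is homologous to
$$\mathrm{Sd}_N\,\phi(c)=\phi(\mathrm{Sd}_N\,c)=\sum_i\epsilon_iE_i(y_0,y).$$
This cycle is made of small simplices, so Lemma \ref{lem-close} applies to it. The same reasoning works with the index $0$ omitted, and we obtain
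\begin{equation}\label{eq-two}
\langle y_0\rangle+\sum_{j=1}^M\langle y_j\rangle=\sum_{i=1}^M\epsilon_i\langle E_i(y_0,y)\rangle,\qquad
\sum_{j=1}^M\langle y_j\rangle=\sum_{i=1}^M\epsilon_i\langle E'_i(y)\rangle.
\end{equation}

Given $y_0\in B_m$, consider the following system in the unknowns $y,y'\in B_m^M$:
\begin{equation}\label{eq-fixed}
(y_i,y'_i)=\begin{cases}
\big(E_i(y_0,y),\ E'_i(y')\big)&\mbox{if }\epsilon_i=1,\\
\big(E'_i(y'),\ E_i(y_0,y)\big)&\mbox{if }\epsilon_i=-1,
\end{cases}\qquad 1\leq i\leq M.
\end{equation}
The right side is a $\frac12$-Lipschitz function of $(y_0,y,y')$ with values in the complete space $B_m^{2M}$. By Banach's theorem, the system has a unique solution, and this solution is a Lipschitz function of $y_0$. In other words, the $y_i$ and $y'_i$ are small simplices of $X(B_m)$, and (\ref{eq-fixed}) holds there with $y_0=\iota_m$.

Apply the first identity of (\ref{eq-two}) to $(\iota_m,y)$, apply the second to $y'$, and subtract. Using (\ref{eq-fixed}), we get
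$$\langle\iota_m\rangle+\sum_i\big(\langle y_i\rangle-\langle y'_i\rangle\big)
=\sum_i\epsilon_i\big(\langle E_i(\iota_m,y)\rangle-\langle E'_i(y')\rangle\big)
=\sum_i\big(\langle y_i\rangle-\langle y'_i\rangle\big).$$
Hence $[c]=\langle\iota_m\rangle=0$, which is (\ref{eq-goal}). The induction is complete, and Proposition \ref{prop-main} and Theorem A follow. $\hfill\square$

\end{document}
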